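# Phase surfaces, disclinations and a hierarchy of pattern energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Newell and Venkataramani averaged the Swift–Hohenberg energy over an ansatz of modulated rolls, obtained an energy resembling that of a thin elastic sheet, and asked whether a hierarchy of such energies can be derived by Γ-convergence. We derive two levels of this hierarchy, with no ansatz, for every sufficiently small fixed stress parameter, as the inverse aspect ratio $\epsilon$ tends to zero. At order one the Γ-limit is the bending energy of a developable phase surface. We find the bending modulus exactly, and it is strictly smaller than the averaged value. At order $\log(1/\epsilon)$ the Γ-limit is an explicit multiple of the total index of the point defects.

We also prove that Gaussian curvature condenses whenever the excess energy is $o(1/\epsilon)$. It converges to a sum of point masses, of weight $\pi/2$ at convex disclinations and $\pi$ at targets. Both results rest on a rigidity estimate which extracts a phase surface from an arbitrary field and bounds its Cross–Newell energy by the microscopic energy.

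## 1. Introduction

A wide layer of fluid heated from below organizes itself into rolls. The physics fixes their width but not their direction, and over long distances they bend, wrap around points and collide along walls. Smectics, block copolymers and fingerprints show the same features. The standard model is the Swift–Hohenberg energy of a real field $w$ with stress parameter $R>0$. If $w=\sqrt R\,u$, its density is $R\,\ell(u)$, where
$$
\ell(u)=\tfrac12(\Delta u+u)^2+R\,W(u),\qquad W(u)=\tfrac14u^4-\tfrac12u^2. \tag{1}
$$
We study it on $\Omega/\epsilon$, with $\Omega\subset\mathbb R^2$ bounded and open, and write $X=\epsilon x$ for the slow variable.

Cross and Newell [2] described such patterns by a slowly varying phase. Newell and Venkataramani [1, 3] showed formally that the averaged energy has a stretching part and a bending part, expressed through the two fundamental forms of the phase surface. They argued heuristically that the Gaussian curvature of this surface condenses on disclinations. They also pointed out that an ansatz gives no control of general configurations, and asked [1, §3] for a counterpart to the hierarchy of plate theories of Friesecke, James and Müller [4].

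The closest rigorous results concern other models. Peletier and Veneroni [5] obtained a bending energy as the Γ-limit of a sharp interface model with a Wasserstein interaction, at a scale which excludes disclinations. Ercolani and Venkataramani [6] start from the phase energy itself. So do Goldman, Merlet, Pegon and Serfaty [7], whose compactness and structure theorems we use. Bronsard et al. [8] prove concentration of the Jacobian for a related energy of oriented vector fields. Reggiani [9, 10] proved that flat lamellae are exact ground states of sharp interface Ohta–Kawasaki energies. We know of no earlier derivation of a bending or disclination Γ-limit from (1).

In section 2 we add a null Lagrangian to (1) so that the energy in excess of straight rolls has a nonnegative density. In section 3 we construct the phase surface of an arbitrary field and prove that its Gaussian curvature condenses. Section 4 contains the main result, Theorem 3, which identifies the two Γ-limits. The outcome is summarized below. Here $\kappa$ is the curvature of the rolls, $d_z\in\{\frac12,1\}$ is the index of a defect, and $K$ is the modulus (15).

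| Excess energy | Limiting patterns | Γ-limit of the rescaled energy |
|---|---|---|
| $O(1)$ | no disclinations | $\frac K2\int\kappa^2$ |
| $O(\log(1/\epsilon))$ | finitely many convex disclinations and targets | $\pi K\sum d_z$ |
| $o(1/\epsilon)$ | isolated convex disclinations and targets | — |
| $O(1/\epsilon)$ | unit director fields, walls allowed | not identified |

The fields need not solve any equation and may contain dislocations. Our one restriction on the model is $0<R<R_0$, for an absolute constant $R_0$ which we do not compute. The parameter $R$ stays fixed as $\epsilon\to0$, so the amplitude is slaved and the regime is that of Cross and Newell.

## 2. Rolls

The aim of this section is to write the excess energy as the integral of a nonnegative density. In this section constants are uniform in $R$, except in (6). In later sections they may depend on $R$.

### 2.1 The preferred roll

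Angle brackets denote the mean over a period. We seek an even periodic function $f$ with
$$
\sigma''+\sigma+RW'(f)=0,\qquad \sigma:=f''+f,\qquad \langle\sigma'f'\rangle=0. \tag{2}
$$
The last condition is the wavenumber selection of Pomeau and Manneville [11].

Put $f=A\cos\vartheta+Rv(\vartheta)$, with $\vartheta=k_0x$ and $k_0^2=1+R^2\nu$, where $v$ contains only $\cos3\vartheta,\cos5\vartheta,\dots$. Divide the differential equation by $R$ and the last condition by $R^2$. At $R=0$ the system is
$$
\tfrac34A^3=A,\qquad (1+\partial_\vartheta^2)^2v=-\tfrac14A^3\cos3\vartheta,\qquad \tfrac12\nu A^2=\langle v'(1+\partial_\vartheta^2)v'\rangle .
$$
It is triangular, with the nondegenerate solution $A^2=\frac43$, $v=-\frac A{192}\cos3\vartheta$, $\nu=-\frac1{512}$. The implicit function theorem gives a solution of (2) depending smoothly on $R$, with $\sigma/R=\frac A{24}\cos3\vartheta+O(R)$. It changes sign under a shift by half a period.

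A *roll* is a function $f(e\cdot x+x_0)$ with $|e|=1$. We set $e_0=\langle\ell(f)\rangle=-R/6+O(R^2)$ and $m=\langle f'^2\rangle=\frac23+O(R)$. Differentiating and then averaging shows that
$$
\ell(f)-\sigma f''+\sigma'f'=e_0. \tag{3}
$$

The function $f$ is monotone between nondegenerate extrema. By Whitney's theorem on even functions, every smooth even function with the period of $f$ is therefore a smooth function of $f$, with smooth dependence on parameters. In this section such functions reduce to polynomials at $R=0$. We extend each to the real line as that polynomial plus $R$ times a smooth, compactly supported function. In particular
$$
f'^2=P(f),\qquad f''=h(f),\qquad h=\tfrac12P',\qquad P(u)=\tfrac43-u^2+O(R).
$$

For a general field let $p=|\nabla u|$ and $s=p^2$, and define
$$
\xi=\Delta u-h(u),\qquad H=s-P(u),\qquad Y=\Delta u\,\nabla u-D^2u\,\nabla u. \tag{4}
$$
The triple $\mathbf d=(\xi,H,Y)$ vanishes on rolls. Let $\delta$ be the distance from $(u,p)$ to the closed curve $\Sigma=\{(f,f')\}$.

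### 2.2 A positive energy density

**Proposition 1.** *For $0<R<R_0$ there is a vector field $Z=a(u,s)\nabla u-b(u,s)Y$ such that, for $u\in H^2_{\rm loc}$,*
$$
\mathcal D:=\ell(u)-e_0+R\,\nabla\cdot Z \tag{5}
$$
*is a function of $(u,\nabla u,D^2u)$ and satisfies*
$$
C^{-1}(\delta^2+\xi^2)\le\mathcal D\le C(1+u^4+s+|D^2u|^2). \tag{6}
$$
*Where $u^2+s\le9$ we have $\mathcal D=\mathcal Q(\mathbf d)$. Here $\mathcal Q$ is a positive definite, rotation invariant quadratic form whose coefficients are Lipschitz functions of $(u,\nabla u)$.*

We define the excess energy by
$$
\mathcal E_\epsilon(u)=\int_{\Omega/\epsilon}\mathcal D\,dx .
$$
It differs from $\int\ell(u)$ by a constant and a boundary term. The two functionals have the same Euler–Lagrange equation, and the same minimizers under clamped boundary conditions. A calibration that likewise depends on the competitor is used for the Ohta–Kawasaki energy in [10]. The proof has four steps.

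**1. Completing the square.** Let $\omega=Y\cdot\nabla u$. Since $Y=\operatorname{cof}(D^2u)\nabla u$,
$$
\nabla s=2(\Delta u\nabla u-Y),\qquad \nabla\cdot Y=2\det D^2u,\qquad \tfrac12Y\cdot\nabla s=s\det D^2u=\omega\Delta u-|Y|^2 .
$$
With $\alpha=a+2sa_s$ and $c=2(sb)_s/s$, these give
$$
\nabla\cdot Z=(\alpha-c\omega)\Delta u+sa_u-(2a_s+b_u)\omega+c|Y|^2 .
$$
Hence
$$
\mathcal D=\tfrac12(\Delta u+u+R\alpha-Rc\omega)^2+R\big[G+T\omega+c|Y|^2-\tfrac R2c^2\omega^2\big], \tag{7}
$$
$$
G=W-\tfrac{e_0}R+sa_u-u\alpha-\tfrac R2\alpha^2,\qquad T=c(u+R\alpha)-2a_s-b_u .
$$

**2. Coefficients near $\Sigma$.** Define $a_0,a_1,b_1$ by
$$
Ra_1(f)f'^3=-\int_0^x\sigma'f',\qquad R\big(a_0(f)+2a_1(f)f'^2\big)=-\sigma,\qquad b_1(f)f'^4=-2\int_0^xa_1(f)f'^3 . \tag{8}
$$
The function $\sigma'f'$ is even, has mean zero and has half the period of $f$. It vanishes to second order at the zeros of $f'$. So the two integrals also have half the period of $f$, and vanish there to third and fourth order. Thus (8) defines smooth functions. At $R=0$ they are $a_0=\frac1{16}u^3-\frac18u$, $a_1=\frac3{32}u$ and $b_1=\frac3{64}$.

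Take $a=a_0+a_1H$ and $b=b_1s$, so that $c=4b_1$. The following hold on $\Sigma$.

- The second equation of (8) gives $u+R\alpha=-h(u)$.
- The third gives $T=-4b_1f''-2a_1-b_1'f'^2=0$.
- The first two give $R(a_0(f)f')'=\sigma'f'-\sigma f''$. So $\mathcal D=0$ on rolls by (3), and then $G=0$ by (7).
- We have $G_s=a_0'+a_1'f'^2+a_1f''=0$. Indeed, differentiating the first two equations shows that $R(a_1'f'^2+3a_1f'')f'$ and $R(a_0'+2a_1'f'^2+4a_1f'')f'$ both equal $-\sigma'$.

**3. Coefficients far from $\Sigma$.** Let $\tau$ be odd with $\tau'(t)=3\min(t^2,9)$. We truncate the coefficients found at $R=0$ by setting
$$
a^0=\tfrac5{32}\tau(u)-\tfrac14u+\tfrac3{32}\,u\,\frac{\tau(p)}p,\qquad c^0=\tfrac3{16}\min(1,27p^{-3}),\qquad b^0=\frac1{2s}\int_0^s s'c^0\,ds'. \tag{9}
$$
For this choice $cu=2a_s$ and $b_u=0$, so $T=Rc\alpha$. Also $|\alpha|\le C|u|$ and $cs\le C$.

Let $G^0=W+sa_u-u\alpha$, $\bar u=\min(|u|,3)$ and $\bar p=\min(p,3)$. Then
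$$
\begin{aligned}
32G^0&=8u^4-5u\tau(u)+5\tau'(u)s+3p\tau(p)-3u^2\tau'(p)-8(u^2+s)\\
&\ge3u^4+15\bar u^2s+3\bar p^2s-9u^2\bar p^2-8(u^2+s).
\end{aligned}
$$
If $|u|\le3$, this is at least $(u^2+s)\big(3(u^2+\bar p^2)-8\big)$. If $|u|\ge3$, we use $9u^2\bar p^2\le\frac32u^4+\frac{243}2s$ and obtain at least $5(u^2+s)$. In both cases $32G^0\ge5(u^2+s)$ when $u^2+s\ge9$.

Now $e_0<0$ and $|T\omega|\le\frac14c|Y|^2+CR^2u^2$. For small $R$, the bracket in (7) is therefore at least $\frac18(u^2+s)+\frac12c|Y|^2$ in this region. Since $\xi$ differs from the expression squared in (7) by at most $C(1+|u|+\sqrt c\,|Y|)$, (6) holds there.

**4. Gluing.** Fix a smooth cutoff $\chi(u^2+s)$, equal to one for $u^2+s\le4$ and to zero for $u^2+s\ge8$. Put
$$
a=\chi\,(a_0+a_1H)+(1-\chi)a^0,\qquad b=\chi\,b_1s+(1-\chi)b^0 .
$$
On the disc $u^2+p^2\le9$ all coefficients are smooth in $(u,p,R)$, and $H$ vanishes simply on $\Sigma$ and nowhere else. By step 2,
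$$
G=\Lambda H^2,\qquad T=T_1H,\qquad \Delta u+u+R\alpha=\xi+\alpha_1H,
$$
with smooth $\Lambda,T_1,\alpha_1$. At $R=0$ the coefficients are (9), for which $\Lambda=\frac3{32}$, $T_1=0$ and $c=\frac3{16}$. So (7) is a positive definite form in $\mathbf d$ for small $R>0$.

Finally, the upper bound in (6) and $|Z|\le C(|u|p+|D^2u|)$ let us extend (5) from smooth fields to $H^2_{\rm loc}$ by approximation. ∎

## 3. Phase surfaces

We now show that a field of low energy has a phase surface, and that the Gaussian curvature of this surface concentrates on points. A *director field* is a vector field defined up to sign. We measure the phase $\theta$ in units of length, so that its graph is the phase surface of [1].

### 3.1 Rigidity

**Theorem 1.** *To each $u\in H^2_{\rm loc}(\Omega/\epsilon)$ one can assign a director field $\mathbf k$, defined away from the boundary, locally smooth and with $|\mathbf k|\le C$, such that for $U\Subset\Omega$ and $\epsilon<\epsilon_0(U,\Omega)$,*
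$$
\int_{U/\epsilon}(1-|\mathbf k|^2)^2+|\nabla\mathbf k|^2+|\nabla\times\mathbf k|\;dx\le C\big(\mathcal E_\epsilon(u)+\epsilon\big). \tag{10}
$$
*Outside at most $C(\mathcal E_\epsilon(u)+\epsilon)$ discs of radius 3, we have $\mathbf k=\pm\nabla\theta$ in $U/\epsilon$ for a phase $\theta$ defined up to sign and periods. On that set $\|u-f(\theta)\|_{H^2}^2$ obeys the same bound.*

The first two terms in (10) form the regularized Cross–Newell energy, and the third accounts for dislocations. The estimate plays the part that geometric rigidity plays in [4].

The rolls form a compact surface $\mathcal M$. They are analytic, and restriction to any disc embeds $\mathcal M$ smoothly in $H^2$. Hence the distances between rolls measured on any two fixed discs are equivalent. For $i\in\mathbb Z^2$ put
$$
q_i=\min\big\{1,\operatorname{dist}^2_{H^2(B_2(i))}(u,\mathcal M)\big\},
$$
and define $q_i^+$ in the same way with $B_3(i)$.

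**1. Fields of small energy are close to rolls.** Suppose $\int_{B_4}\mathcal D(u_j)\to0$. By (6), $u_j$ is bounded in $H^1(B_4)$ and $\Delta u_j-h(u_j)\to0$ in $L^2$. Since $h$ is Lipschitz, a subsequence converges in $H^2_{\rm loc}(B_4)$. The limit is a smooth solution of $\Delta u=h(u)$ and $|\nabla u|^2=P(u)$. It is not constant, because $h$ and $P$ have no common zero.

Near a point where $\nabla u\neq0$, write $u=f(\theta)$. Then $|\nabla\theta|=1$ and $\Delta\theta=0$, so $\theta$ is affine. Thus $u$ equals a roll $F$ on an open set. As $|\Delta(u-F)|\le C|u-F|$, unique continuation gives $u=F$ in $B_4$.

**2. A linear estimate.** For every $\eta>0$ there is $C_\eta$ such that
$$
q_i\le C_\eta\int_{B_4(i)}\mathcal D+\eta\,q_i^+. \tag{11}
$$
If not, there are fields $u_j$ with $q_0>j\int_{B_4}\mathcal D+\eta q_0^+$. By step 1, $t_j^2:=q_0^+\to0$, and also $\int_{B_4}\mathcal D=o(t_j^2)$. Write $u_j=F_j+t_j\phi_j$, with $F_j\in\mathcal M$ and $\|\phi_j\|_{H^2(B_3)}=1$. After a rotation and passage to a subsequence, $F_j\to F=f(x_1+x_0)$ and $\phi_j\rightharpoonup\phi$.

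By (6), $\xi/t_j\to0$ in $L^2$. Since $|H|\le C(\delta+\delta^2)$, also $H/t_j\to0$ in $L^1$. Therefore
$$
\Delta\phi=h'(F)\phi,\qquad f'\partial_1\phi=f''\phi .
$$
Moreover $\Delta\phi_j$ converges strongly in $L^2(B_3)$, so $\phi_j\to\phi$ in $H^2(B_2)$.

Near a point where $f'\ne0$, the second equation gives $\phi=f'\gamma(x_2)$, and the first gives $\gamma''=0$. By unique continuation $\phi=f'\,(\gamma_0+\gamma_1x_2)$ in $B_3$. This is an infinitesimal translation and rotation of $F$. Moving $F_j$ accordingly gives $q_0=o(t_j^2)$, which contradicts $q_0>\eta t_j^2$.

**3. Summation.** Comparing the best rolls on overlapping discs gives $q_i^+\le C\sum_{|j-i|\le3}q_j$. The last term of (11) can now be absorbed, as is usual in elliptic regularity theory. For a suitable fixed $\eta$, and any set $V$ at distance more than 10 from the boundary,
$$
\sum_{i\in V}q_i\le C\mathcal E_\epsilon(u)+\tfrac12\sum_{\operatorname{dist}(i,V)\le3}q_i .
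$$
Start from the 10-neighborhood $V$ of $U/\epsilon$. We may iterate a number of times proportional to $1/\epsilon$, and the final sum is $O(\epsilon^{-2})$ because $q_i\le1$. Hence $\sum_{i\in V}q_i\le C\mathcal E_\epsilon(u)+\epsilon$.

**4. The phase.** Call $i$ good if $q_i$ is below a small fixed threshold, and let $f(\theta_i)$, with $\theta_i$ affine, be a best roll there. Let $\{\zeta_i\}$ be a periodic partition of unity subordinate to the discs $B_1(i)$.

For good sites with $|i-j|<2$, exactly one of the functions $\pm\theta_j+2\pi\mathbb Z/k_0$ lies within $C\sqrt{q_i+q_j}$ of $\theta_i$ on $B_2(i)$. Using these representatives, put $\theta=\sum\zeta_j\theta_j$ at points farther than 1 from all bad sites. A change of the reference site $i$ changes $\theta$ only by a sign and a period. Within $B_1(i)$,
$$
\|\theta-\theta_i\|_{C^2}^2\le C\sum_{|j-i|<2}q_j .
$$
Let $\psi$ be a smooth cutoff with bounded gradient, equal to zero within distance 2 of the bad sites and to one beyond distance 3. Set $\mathbf k=\pm\psi\nabla\theta$. Each bad site contributes at most $C\le C'q_i$ to (10), so step 3 proves the theorem. ∎

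### 3.2 Condensation of Gaussian curvature

For a unit director field $n$ on $\Omega$, we write $u_\epsilon\to n$ if
$$
(\nabla u_\epsilon\otimes\nabla u_\epsilon)(X/\epsilon)\to m\,n\otimes n\quad\text{in distributions.}
$$
We call $n$ *ruled* if there is a locally finite set $S$ of defects with the following properties.

- The field $n\otimes n$ is locally Lipschitz in $\Omega\setminus S$.
- For $X\notin S$, it is constant on the component of $(X+\mathbb Rn(X))\cap(\Omega\setminus S)$ that contains $X$.
- Each $z\in S$ is the center of a disc in which $n$ is either radial (a target, of index $d_z=1$), or radial in one half and Lipschitz in the other (a convex disclination, of index $d_z=\frac12$).

We call the radial part the *fan* of $z$. It has angle $2\pi d_z$. Away from $S$ we have locally $n=\nabla\Theta$ and $D^2\Theta=\kappa\,n^\perp\otimes n^\perp$, where $\kappa=\nabla\cdot n$. Neither $\kappa^2$ nor $\kappa n$ depends on the sign of $n$.

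**Theorem 2.** *If $\mathcal E_\epsilon(u_\epsilon)=O(1/\epsilon)$, then a subsequence converges to a unit director field. If $u_\epsilon\to n$ and $\mathcal E_\epsilon(u_\epsilon)=o(1/\epsilon)$, then $n$ is ruled, and for every $\zeta\in C_c^\infty(\Omega)$,*
$$
\lim\int\det\nabla\mathbf k_\epsilon\;\zeta(\epsilon x)\,dx=\frac1m\lim\int\det D^2u_\epsilon\;\zeta(\epsilon x)\,dx=\pi\sum_{z\in S}d_z\,\zeta(z). \tag{12}
$$

The first integrand is the Jacobian used in [1] to measure Gaussian curvature. The second shows that the condensation can be read directly from the microscopic field.

**1. Compactness.** We use the following result of [7], which combines their compactness theorem for a relaxed curl constraint with their Theorem 1.2. Let $\mathbf k_\epsilon(X)$ be uniformly bounded, locally smooth director fields on a bounded domain, and put
$$
I_\epsilon=\int\epsilon|\nabla\mathbf k_\epsilon|^2+\epsilon^{-1}(1-|\mathbf k_\epsilon|^2)^2+|\nabla\times\mathbf k_\epsilon|\;dX .
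$$
*If $I_\epsilon$ is bounded, a subsequence of $\mathbf k_\epsilon\otimes\mathbf k_\epsilon$ converges in $L^1$ to $n\otimes n$ with $|n|=1$. If $I_\epsilon\to0$, then $n$ is ruled.*

In the slow variable, (10) says that $I_\epsilon\le C\epsilon(\mathcal E_\epsilon+\epsilon)$ on each $U\Subset\Omega$. So the result applies on an exhaustion of $\Omega$.

**2. Averaging.** Along this subsequence, for continuous $\Phi$ of at most quadratic growth,
$$
\Phi(u_\epsilon,\nabla u_\epsilon)(X/\epsilon)\to\langle\Phi(f,f'n(X))\rangle\quad\text{in distributions.} \tag{13}
$$
To see this, tile $U/\epsilon$ by squares of a fixed large side $\rho$. For all but $O(\epsilon^{-3/2})$ squares, the $q_i$ within distance 6 sum to at most $\epsilon^{1/2}$. On such a square, $u_\epsilon$ is $o(1)$-close in $H^2$ to a single roll, whose direction is $o(1)$-close to $\pm\mathbf k_\epsilon$. The mean of $\Phi$ there is $\langle\Phi(f,f'\mathbf k_\epsilon)\rangle+O(1/\rho)+o(1)$. The other squares are negligible, since $|\Phi|\le C(1+\mathcal D)$.

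Letting $\epsilon\to0$ and then $\rho\to\infty$ proves (13). In particular $u_\epsilon\to n$.

**3. The Jacobian.** Every $H^1$ vector field satisfies
$$
2\det\nabla\mathbf k=-\nabla\cdot\nabla\cdot(\mathbf k^\perp\otimes\mathbf k^\perp)-2\nabla\cdot(\mathbf k^\perp\,\nabla\times\mathbf k). \tag{14}
$$
For gradients this is the familiar very weak Hessian determinant. The identity is even in $\mathbf k$, so it holds for director fields. We apply it to $\mathbf k_\epsilon$, whose curl contributes $O(\epsilon\mathcal E_\epsilon+\epsilon^2)$ by (10), and to $\nabla u_\epsilon$. Both limits in (12) equal the action of $-\frac12\nabla\cdot\nabla\cdot(n^\perp\otimes n^\perp)$ on $\zeta$.

For ruled $n$ we have $\nabla\cdot(n^\perp\otimes n^\perp)=-\kappa n\in L^1_{\rm loc}(\Omega)$. By (14) applied to $n$, the field $\kappa n$ is divergence free away from $S$. In the fan of $z$ it equals $(X-z)/|X-z|^2$, and elsewhere near $z$ it is bounded. Hence $\nabla\cdot(\kappa n)$ consists of point masses $2\pi d_z$ at the defects. ∎

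## 4. Pattern energies through Γ-convergence

We turn to the sharp limiting energies. Let $\mathcal L=(1+\partial_x^2)^2+RW''(f)$ act on odd functions with the period of $f$. It annihilates $f'$, and for small $R$ its other eigenvalues exceed 8. Since $\langle\sigma'f'\rangle=0$, we may define
$$
K=\min_{g\text{ odd}}\big\{m+4\langle\sigma'g\rangle+\langle g\mathcal Lg\rangle\big\}=m-4\langle\sigma'\mathcal L^{-1}\sigma'\rangle=m\Big(1-\frac{R^2}{1024}+O(R^3)\Big). \tag{15}
$$
The phase equation in [1] corresponds to the value $m$, that is, to $g=0$. The true modulus is smaller because the profile of a curved roll relaxes.

For ruled $n$ put
$$
F_0(n)=\frac K2\int_\Omega\kappa^2\,dX,\qquad F_1(n)=\pi K\sum_{z\in S}d_z,
$$
and let $F_0=F_1=+\infty$ for all other $n$.

**Theorem 3.** *Let $0<R<R_0$. If $u_\epsilon\to n$, then*
$$
\liminf\mathcal E_\epsilon(u_\epsilon)\ge F_0(n),\qquad \liminf\frac{\mathcal E_\epsilon(u_\epsilon)}{\log(1/\epsilon)}\ge F_1(n).
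$$
*Suppose also that $t\overline\Omega\subset\Omega$ for $0<t<1$, as holds for a convex domain containing the origin. Then each bound, whenever it is finite, is attained as a limit by some sequence $u_\epsilon\to n$.*

Thus $F_0$ and $F_1$ are the Γ-limits at orders 1 and $\log(1/\epsilon)$, and Theorem 2 supplies the compactness. The functional $F_0$ is the analogue of Kirchhoff's plate energy. In terms of the fundamental forms $(E,F,G)$ and $(L,M,N)$ of the graph of $\Theta$, it is $K\int(L+N)^2\,dX$ under the constraint $E+G=3$.

### 4.1 The bending modulus

We first express $K$ through $\mathcal Q$. In this subsection $\mathcal Q$ is evaluated along the roll $f(x_1)$.

**1. The cell problem.** For smooth odd periodic $g$ let
$$
\mathbf d[g]=\big(f'+g''-h'(f)g,\;\;2(f'g'-f''g),\;\;f'^2e_1\big).
$$
We claim that
$$
2\langle\mathcal Q(\mathbf d[g])\rangle=m+4\langle\sigma'g\rangle+\langle g\mathcal Lg\rangle. \tag{16}
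$$
By (5), $\ell$ and $\mathcal D$ have the same mean second variation under doubly periodic perturbations. Take the perturbation $\varphi(x_1)\cos lx_2$ with $\varphi=g-l^{-2}f'$.

Since $f'''=h'(f)f'$, the linearization of $\mathbf d$ is $\mathbf d[g]\cos lx_2+O(l)$. So the quadratic part of the mean of $\mathcal D$ is $\frac12\langle\mathcal Q(\mathbf d[g])\rangle+O(l)$. That of $\ell$ is
$$
\tfrac14\big\langle\varphi\,(\mathcal L-2l^2(1+\partial_x^2)+l^4)\varphi\big\rangle=\tfrac14\big(\langle g\mathcal Lg\rangle+4\langle\sigma'g\rangle+m\big)+O(l^2),
$$
where we used (2). Letting $l\to0$ proves (16).

From now on $g$ is a minimizer in (15), which is smooth. We write $\mathbf d_*=\mathbf d[g]=(\xi_*,H_*,f'^2e_1)$ and $\mathcal Q_*=\mathcal Q(\mathbf d_*)$. The function $\mathcal Q_*$ is even and periodic, with mean $K/2$.

**2. The optimal stress.** There are smooth functions $\lambda$ and $\mu$ such that
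$$
\nabla\mathcal Q(\mathbf d_*)=\big(2\mu(f)f',\;\mu'(f)f',\;-(2\mu+\lambda)(f)\,e_1\big),\qquad \langle\lambda(f)f'^2\rangle=-K. \tag{17}
$$
Indeed, by (7) the first two components of $\nabla\mathcal Q(\mathbf d_*)$ are odd, and the third is an even multiple of $e_1$. So the first and third components define $\mu$ and $\lambda$.

Let $\rho$ be the second component minus $\mu'(f)f'$. For odd $\gamma$ we have $(f'\gamma'-f''\gamma)'=f'(\gamma''-h'(f)\gamma)$. Minimality of $g$ therefore gives $\langle\rho\,(f'\gamma'-f''\gamma)\rangle=0$. It follows that $\rho'f'+2\rho f''=0$. So $\rho f'^2$ is constant, and hence $\rho=0$.

Finally, $H_*'=2f'\xi_*-2f'^2$, and so
$$
K=\langle\mathbf d_*\cdot\nabla\mathcal Q(\mathbf d_*)\rangle=\langle(\mu(f)H_*)'-\lambda(f)f'^2\rangle=-\langle\lambda(f)f'^2\rangle .
$$

### 4.2 The energy of curved rolls

Suppose $u_\epsilon\to n$ and $\mathcal E_\epsilon(u_\epsilon)=o(1/\epsilon)$. We show that for every open $U\subset\Omega$,
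$$
\liminf\int_{U/\epsilon}\mathcal D\,dx\ge\frac K2\int_U\kappa^2\,dX. \tag{18}
$$
Together with Theorem 2, this gives the first lower bound of Theorem 3.

The definitions (4) imply the exact identities
$$
\nabla H=2\xi\nabla u-2Y,\qquad \nabla\cdot(\nabla^\perp u\otimes\nabla^\perp u)=-Y .
$$
With the cutoff $\chi$ of section 2.2, and for $V\in C_c^\infty(U;\mathbb R^2)$ evaluated at $\epsilon x$, set
$$
\Pi=\chi\big(\mu(u)H\,I+\lambda(u)\nabla^\perp u\otimes\nabla^\perp u\big),\qquad
\mathbf m=\chi\big(2\mu\,V\cdot\nabla u,\;\mu'\,V\cdot\nabla u,\;-(2\mu+\lambda)V\big).
$$
Then $V\cdot(\nabla\cdot\Pi)=\mathbf m\cdot\mathbf d+O(\mathcal D)$. The error comes from $\nabla\chi$. On its support $|H|\ge1$, so that $|\nabla\chi|\le C(1+|\xi|+|Y|)\le C\mathcal D$.

Let $\mathcal Q^*$ be the Legendre transform of $\mathcal Q$. Pointwise, $\mathcal D\ge\epsilon\,\mathbf m\cdot\mathbf d-\epsilon^2\mathcal Q^*(\mathbf m)$. Integration by parts gives
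$$
(1+C_V\epsilon)\int_{U/\epsilon}\mathcal D\,dx\ge-\int_U\big[\nabla V:\Pi+\mathcal Q^*(\mathbf m)\big]\,dX .
$$

By (13) and (17), $\Pi$ converges to $-K\,n^\perp\otimes n^\perp$. Likewise $\mathcal Q^*(\mathbf m)$ converges to a quadratic form $\mathcal B_n(V)$ with bounded coefficients. On a roll of direction $n$, the choice $V=n$ makes $\mathbf m$ the rotated copy of $\nabla\mathcal Q(\mathbf d_*)$. Hence $\mathcal B_n(n)=\langle\mathcal Q_*\rangle=K/2$. We obtain
$$
\liminf\int_{U/\epsilon}\mathcal D\,dx\ge\int_U K\,V\cdot\kappa n-\mathcal B_n(V)\,dX .
$$
Let $V\to\kappa n\,\mathbf 1_{U'}$ in $L^2$, where $U'\Subset U\setminus S$, and then let $U'$ exhaust $U\setminus S$. This proves (18).

### 4.3 The energy of disclinations

Suppose $u_\epsilon\to n$ and $\mathcal E_\epsilon(u_\epsilon)\le C\log(1/\epsilon)$, and fix a defect $z$. For the second lower bound it suffices to find energy $(\pi Kd_z-o(1))\log(1/\epsilon)$ within distance $o(1/\epsilon)$ of $z/\epsilon$.

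As in the ball constructions for Ginzburg–Landau vortices [12, 13], we add the contributions of annuli. A bound using only the degree would be quadratic in $d_z$ and would miss half the energy of a convex disclination. We show instead that a fan is present at almost every scale.

**1. Blow-ups.** Fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. Put
$$
M(y,r)=\frac1{\pi m}\int\det D^2u_\epsilon(x)\,\zeta\Big(\frac{x-y}r\Big)\,dx .
$$
By (12) we can choose $r_0$ with $\epsilon r_0\to0$, $\epsilon r_0\ge1/\log(1/\epsilon)$ and $M(z/\epsilon,r_0)\to d_z$. Let $r_j=2^{-j}r_0$, and let $J$ be the last index with $r_J\ge\log^2(1/\epsilon)$. Then $J\log2=(1+o(1))\log(1/\epsilon)$.

Take any centers $y$ within $8r_0$ of $z/\epsilon$ and any radii $r\in[r_J,r_0]$, both depending on $\epsilon$. The total energy is $o(r)$. So Theorem 2 and (18) apply to $u_\epsilon(y+\cdot)$ on every ball, with $1/r$ in place of $\epsilon$. A subsequence converges to a ruled field on $\mathbb R^2$, which we call a blow-up at $(y,r)$.

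By (12), $M(y+ry',tr)$ converges locally uniformly in $(y',t)$ to $\sum d_{z'}\,\zeta((z'-y')/t)$, summed over the defects $z'$ of the blow-up. All these indices are positive.

**2. Chains.** A *chain of level* $d\in\{\frac12,1\}$ is a sequence of points $y_j$, $j_1\le j\le j_2$, with
$$
|y_{j+1}-y_j|\le2r_j,\qquad M(y_j,r_j)\ge d-\tfrac14 .
$$
For small $\epsilon$, every chain of level $\frac12$ can be continued to $j=J$. Otherwise, blow up at a last point $(y_j,r_j)$. The limit has a defect $z'\in B_2$, and $y_j+r_jz'$ continues the chain, a contradiction.

**3. The energy along a chain.** Let $y$ be the last point of a chain of level $d$, so that $|y-y_j|\le4r_j$. Given $\eta>0$, we claim that there is $N\ge3$ such that, for small $\epsilon$ and $j_1\le j\le j_2-N$,
$$
\int_{r_{j+1}<|x-y|<r_j}\mathcal D\,dx\ge(\pi Kd-\eta)\log2 .
$$
If not, there are counterexamples with $\epsilon\to0$ and $j_2-j\to\infty$. Blow up at $(y,r_j)$. For each fixed $i$, the bound on $M(y_{j+i},r_{j+i})$ shows that the limit has total index at least $d$ in the closed disc of radius $6\cdot2^{-i}$. So the origin is a defect of index at least $d$.

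All but countably many rays of its fan miss the other defects and therefore extend to infinity. Thus the limit is radial in a sector of angle $2\pi d$, and $\int\kappa^2\ge2\pi d\log2$ on $B_1\setminus \overline{B}_{1/2}$. This contradicts (18).

**4. Counting scales.** If $d_z=\frac12$, we apply step 3 to a chain on $[0,J]$ starting at $z/\epsilon$, and let $\eta\to0$.

If $d_z=1$, take a maximal chain of level 1 on $[0,j_*]$, with $j_*\le J$. If $J-j_*$ stays bounded, we conclude in the same way. Otherwise, pass to a subsequence with $J-j_*\to\infty$ and blow up at $(y_{j_*},r_{j_*})$. The limit has total index at least 1 in $B_2$. It has no target there, since a target would continue the chain. So it has two distinct defects $z_1,z_2\in B_2$.

Fix $i$ with $20\cdot2^{-i}<|z_1-z_2|$. At index $j_*+i$, start chains of level $\frac12$ from $y_{j_*}+r_{j_*}z_1$ and $y_{j_*}+r_{j_*}z_2$, and continue them to $J$. Their annuli lie in disjoint discs of radius $5r_{j_*+i}$ inside $B(y_{j_*},3r_{j_*})$. The annuli of the first chain with $j\le j_*-N$ lie outside that ball. Together the three chains give at least
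$$
(\pi K-2\eta)(J-2N-i)\log2 .
$$
This proves the second lower bound.

### 4.4 Recovery sequences

**1. A pointwise estimate.** Let $u=f(\theta)+\beta g(\theta)$, with $\theta\in W^{2,\infty}_{\rm loc}$ and $\beta\in C^2$. For a unit vector $n$ put
$$
\varrho=|\nabla\theta-n|+|D^2\theta-\beta\,n^\perp\otimes n^\perp|+\beta^2+|\nabla\beta|+|D^2\beta| .
$$
When $\varrho$ is small,
$$
\nabla u=(f'+\beta g')n+O(\varrho),\qquad D^2u=(f''+\beta g'')\,n\otimes n+\beta f'\,n^\perp\otimes n^\perp+O(\varrho).
$$
In the frame with $e_1=n$ this gives $\mathbf d=\beta\,\mathbf d_*(\theta)+O(\varrho)$. By Proposition 1,
$$
\sqrt{\mathcal D}\le|\beta|\sqrt{\mathcal Q_*(\theta)}+C\varrho. \tag{19}
$$

**2. Reduction.** Replacing $n(X)$ by $n(tX)$ with $t<1$ increases neither $F_0$ nor $F_1$, and these fields converge to $n$ as $t\to1$. By a diagonal argument, we may assume that $n$ is ruled near $\overline\Omega$, with finitely many defects and none on $\partial\Omega$.

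**3. Order one.** If $F_0(n)<\infty$, there are no defects, since $\kappa$ is not square integrable in a fan. So $n=\nabla\Theta$ with $\Theta\in W^{2,\infty}(\Omega)$. For $\tilde\kappa\in C_c^\infty(\Omega)$ take
$$
\theta=\epsilon^{-1}\Theta(\epsilon x),\qquad \beta=\epsilon\,\tilde\kappa(\epsilon x).
$$
Then $\varrho=\epsilon|\kappa-\tilde\kappa|+O(\epsilon^2)$. Since $|\nabla\Theta|=1$, the coarea formula shows that periodic functions of $\Theta/\epsilon$ converge weakly to their means. Hence $u_\epsilon\to n$, and (19) gives
$$
\limsup\sqrt{\mathcal E_\epsilon(u_\epsilon)}\le\sqrt{K/2}\,\|\tilde\kappa\|_{L^2}+C\|\kappa-\tilde\kappa\|_{L^2}.
$$
Let $\tilde\kappa\to\kappa$ in $L^2$ and take a diagonal sequence.

**4. Logarithmic order.** From each defect cut a slit to $\partial\Omega$, along a ray of its fan whose line contains no other defect. The field $n$ is parallel to each slit, so the closed slits are disjoint. The slit domain is simply connected, and on it $n=\nabla\Theta$. On each side of the slit from $z$, the traces of $\Theta-\Theta(z)$ and of its gradient are those of $\pm|X-z|$.

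Let $\chi_z$ be a smooth cutoff equal to one near this slit and to zero near the others. Put
$$
\theta=\epsilon^{-1}\Theta(\epsilon x)+\sum_z t_z\,\chi_z(\epsilon x),
$$
with $t_z\in[0,2\pi/k_0)$ chosen so that $\theta(z/\epsilon)$ is a multiple of the period. Since $f$ is even, $f(\theta)$ is $C^1$ across the slits.

In the fan of $z$ let $\tilde\kappa=\kappa\,\psi_1\psi_2$, and let $\tilde\kappa=0$ outside the fans. Here $0\le\psi_1\le1$ is a smooth function of the polar angle. It vanishes near the slit and near the edges of the fan, and equals one on the fan except for angles of total measure $\eta$. The radial cutoff $\psi_2$ equals one near $z$ and has small support.

Take $\beta=\epsilon\,\tilde\kappa(\epsilon x)$. With $r$ the distance from $x$ to $S/\epsilon$,
$$
\varrho\le\mathbf 1_{\rm fan}\,\frac{1-\psi_1}r+C_\eta(r^{-2}+\epsilon).
$$
This is small outside discs of a fixed radius about $S/\epsilon$. Inside those discs we multiply $u$ by a cutoff that vanishes near the center. By (6) this costs $O(1)$.

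Outside the discs, $\int\varrho^2\le C\eta\log(1/\epsilon)+C_\eta$. On the support of $\beta$ we have $\theta=\pm r$ modulo periods, so
$$
\int\beta^2\mathcal Q_*(\theta)\,dx\le\sum_z2\pi d_z\int_1^{C/\epsilon}\mathcal Q_*(r)\,\frac{dr}r=F_1(n)\log(1/\epsilon)+O(1).
$$
As before $u_\epsilon\to n$. We apply (19), let $\eta\to0$ and take a diagonal sequence. This completes the proof of Theorem 3. ∎

### 4.5 Consequences and open questions

**1. Clamped minimizers.** Let $n$ have finitely many defects, all inside a smooth domain $U\Subset\Omega$, and let $u_\epsilon^*$ be its logarithmic recovery sequence. Let $u_\epsilon$ minimize the original energy $\int\ell(u)$ among fields equal to $u_\epsilon^*$ outside $U/\epsilon$. These fields solve the stationary Swift–Hohenberg equation in $U/\epsilon$, and $\mathcal E_\epsilon(u_\epsilon)\le\mathcal E_\epsilon(u_\epsilon^*)$.

Any limit of $u_\epsilon$ is ruled and agrees with $n$ outside $U$. Testing $\nabla\cdot(\kappa n)$ with a cutoff equal to one near $\overline U$ shows that it has the same total index. By Theorem 3,
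$$
\mathcal E_\epsilon(u_\epsilon)=\Big(\pi K\sum d_z+o(1)\Big)\log(1/\epsilon).
$$
Along subsequences, the Gaussian curvature of these solutions condenses on at most $2\sum d_z$ points.

**2. Convex and concave disclinations.** A convex disclination costs $\frac\pi2K\log(1/\epsilon)$ to leading order. The concave disclination of [1], with constant directors in three sectors, is not ruled. By Theorem 2, every sequence converging to it has $\liminf\epsilon\,\mathcal E_\epsilon>0$. Cutting off three rolls along the walls gives $\mathcal E_\epsilon=O(1/\epsilon)$. The logarithmic and linear laws reported in [1] for the phase model therefore hold for the microscopic energy.

Several questions remain open.

1. How far from onset does Theorem 3 hold? We used small $R$ only in section 2 and for the spectrum of $\mathcal L$.
2. What is the Γ-limit at order $1/\epsilon$? Concave disclinations live at this order, where we have proved compactness but not the condensation of curvature.
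3. In both of our limits stretching appears as a constraint. On domains whose length is the square of their width we expect it to compete with bending, as in the Föppl–von Kármán theory. We have not derived that limit.
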